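\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\one}{{\bf 1}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sH}{{\sf H}}
\newcommand{\sK}{{\sf K}}
\newcommand{\sV}{{\tt V}}
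\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\begin{document}
\title{Wedge domains and the type of double cone algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is an old question in Algebraic Quantum Field Theory whether the axioms
force the algebra of a double cone to be a factor, and to be of
type~III$_1$. The existing results need assumptions on the short distance
behavior or on the model. We show that isotony, translation covariance,
positivity of the energy, uniqueness of the vacuum and the Reeh--Schlieder
property imply, for almost every radius, that the double cone algebra is a
factor of type~III$_1$, that the vacuum has trivial centralizer, and that the
modular operator has purely absolutely continuous spectrum on the orthogonal
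complement of the vacuum. Exceptional radii do occur, and they can be dense,
even for local Poincar\'e covariant nets.

The proof combines the double cones of all radii into one real subspace whose
endomorphism semigroup contains a wedge domain, and then uses the complex
modular time on the associated tube domain. The statements on factoriality
and type also hold for thermal states, and hence for nets with the
Bisognano--Wichmann property on de Sitter space, anti de Sitter space and other
causal homogeneous spaces.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:1}

Let $M=\R^{1,d-1}$, $d\geq 2$, be Minkowski space and let $\cH$ be a separable
complex Hilbert space with $\dim\cH>1$. In Algebraic Quantum Field Theory
(\cite{Ha96}), the vacuum sector of a model is a net of von Neumann algebras
$\cA(\cO)\subseteq B(\cH)$, indexed by the open subsets $\cO\subseteq M$.
We shall use only the following of its properties:
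\begin{itemize}
\item[(Iso)] $\cO_1\subseteq\cO_2$ implies $\cA(\cO_1)\subseteq\cA(\cO_2)$.
\item[(Cov)] There is a continuous unitary representation $U$ of the
translation group with $U(x)\cA(\cO)U(x)^{-1}=\cA(\cO+x)$.
\item[(Vac)] The generator $H$ of the time translations $U(te_0)=e^{itH}$
satisfies $H\geq0$ and $\ker H=\C\Omega$ for a unit vector $\Omega$.
\item[(RS)] $\Omega$ is cyclic and separating for $\cA(\cO)$ if $\cO$ is
bounded and non-empty.
\end{itemize}
The last one is the conclusion of the Reeh--Schlieder Theorem. The basic bounded
regions are the {\it double cones}
\[ \cD_R:=\{(x_0,{\bf x})\colon |x_0|+\|{\bf x}\|<R\},\qquad R>0,\]
and their Poincar\'e transforms. We call $R$ the {\it radius}.

The question whether $\cA(\cD_R)$ is a factor, and of which type, goes back to
the 1960s; see \cite[\S V.6]{Ha96} and \cite{Yn05} for surveys. The expected
answer is that it is a factor of type III$_1$. The main earlier results are the
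following.
\begin{itemize}
\item From the general axioms, Kadison showed that local algebras are not of
finite type (\cite{Ka63}), and Borchers that their non-zero projections become
equivalent to $\one$ in a slightly larger local algebra (\cite{Bo67}).
\item The algebra of a {\it wedge} is a factor of type III$_1$, by work of
Driessler and Longo (\cite{Dr75,Lo79}). Here one uses that a lightlike
translation maps the wedge into itself. There are versions for wedges in
de Sitter space (\cite{BB99}) and, due to Morinelli and Neeb, for general
Lie groups (\cite{MN24}).
\item Double cones can be treated for free fields (\cite{Ar64,HL82}) and in the
presence of dilation or conformal symmetry (\cite{Dr77,BGL93}).
\item Fredenhagen proved that double cone algebras are of type III$_1$ if the
Bisognano--Wichmann property holds and the theory has a non-trivial scaling
limit (\cite{Fr85}; see also \cite{BV95}). Adding nuclearity, Buchholz,
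D'Antoni and Fredenhagen found that they are tensor products of the injective
factor of type III$_1$ with their center (\cite{BDF87}). These results leave
the center undetermined.
\end{itemize}
The difficulty is that no non-zero translation maps a double cone into itself
and that its modular group is in general not geometric. Even for the massive
free field, this group is hard to describe (see \cite{BCM23}, and \cite{AF26}
for $d=2$). We know of no earlier result that derives factoriality or type~III
for double cones from the axioms alone.

Our main result (Theorem~\ref{thm:mink}) asserts that (Iso), (Cov), (Vac) and
(RS) imply, {\it for Lebesgue almost every $R>0$}, that
\begin{itemize}
\item $\cA(\cD_R)$ is a factor of type III$_1$,
\item the centralizer of the vacuum state in $\cA(\cD_R)$ is $\C\one$,
\item the modular operator of $(\cA(\cD_R),\Omega)$ has purely absolutely
continuous spectrum on $\Omega^\bot$, so that the modular group is mixing.
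\end{itemize}
With the split property, almost every $\cA(\cD_R)$ is therefore the injective
factor of type III$_1$ (Corollary~\ref{cor:split}). For almost every radius, this
removes both the scaling hypothesis and the center from the theorem of
\cite{BDF87}.

Our second result (Theorem~\ref{thm:ex}) shows that ``almost every'' cannot be
replaced by ``every'': for each countable set of radii, there is a local
Poincar\'e covariant net with the four properties above whose algebras have a
non-trivial center at these radii. So the answer to the question is positive for
almost all radii and negative for a prescribed one. We do not know whether
further axioms, such as additivity, exclude exceptional radii
(Problem~\ref{prob:1}).

Our third result (Theorem~\ref{thm:hom}) concerns nets on homogeneous spaces. It
extends the statement on factoriality and type to the case where the positivity
of the energy is replaced by the Bisognano--Wichmann property.

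The proofs can be phrased in the language of wedge domains developed by Neeb and
\'Olafsson in \cite{NO23}. There, an Euler element $h$ and an invariant cone $C$
determine cones $C_\pm$ in the $(\pm1)$-eigenspaces of $h$ with
$C_+-C_-\subseteq C$, and a wedge domain has three equivalent descriptions: by
the cone $C_++C_-$, by the positivity of the modular vector field, and by a KMS
condition, according to which the modular orbits extend to holomorphic maps
from a strip into a tube domain. In representations of positive energy,
$C_++C_-$ generates a semigroup of endomorphisms of a standard subspace
(\cite{Ne22}).

To deal with bounded regions, we treat the radius as an additional
coordinate. Let $\sH_R$ be the closure of $\{A\Omega\colon A=A^*\in\cA(\cD_R)\}$
and consider
\[ \sV:=\int^\oplus\sH_R\,dR\subseteq L^2(\R,\cH).\]
On this Hilbert space, $\R^2$ acts by time translations and shifts of the
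radius. Since $\cD_R+te_0\subseteq\cD_{R+a}$ for $a\geq|t|$, {\it the
endomorphism semigroup of $\sV$ contains the wedge domain $\{(t,a)\colon a>|t|\}$.}
The generators of the two boundary rays are not semibounded, so the theorems on
wedge algebras do not apply. But their difference is positive, and this is
enough. The complex modular time on the tube domain yields a contraction $\Phi$
with $\Phi\sV\subseteq\sV$ whose imaginary part is strictly positive where $H$
is. It follows that $\sV\cap\sV'\subseteq\ker H$, which means that almost all
centralizers are trivial. A quantitative form of this argument, applied to
tensor squares as in \cite[\S 8.2]{NO23}, gives absolute continuity.

Some further ingredients have well-known models. Bounded holomorphic functions
act on standard subspaces in the work of Longo and Witten (\cite{LW11}).
Averaging spectral measures over a parameter is familiar from \cite{SW86}, and
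the passage from an averaged correlation estimate to $L^2$-densities for almost
all parameters is used, for instance, in \cite{PS96}.\\

\noindent{\bf Structure of this paper:}
Section~\ref{sec:2} collects what we need on a single real subspace. The
contraction $\Phi$ is constructed in Section~\ref{sec:3}. In Section~\ref{sec:4}
we apply it to families of real subspaces, and in Section~\ref{sec:5} we deduce
the results on von Neumann algebras. Section~\ref{sec:6} contains the nets with
exceptional radii and Section~\ref{sec:7} two open problems. An appendix
recalls why a state with trivial centralizer forces type III$_1$.\\

\noindent{\bf Notation:}
\begin{itemize}
\item Hilbert spaces are separable, and scalar products are linear in the second
argument. ``Almost every'' refers to Lebesgue measure.
\item $\chi_B$ is the indicator function of the set $B$.
\item For a real subspace $\sH\subseteq\cH$, we put
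$\sH':=\{\eta\in\cH\colon \Im\la\xi,\eta\ra=0\mbox{ for all }\xi\in\sH\}$.
\item For a state $\omega$ of a von Neumann algebra $\cM$, the {\it centralizer}
is the $*$-subalgebra
$\cM^\omega:=\{A\in\cM\colon\omega(AB)=\omega(BA)\mbox{ for all }B\in\cM\}$.
\item For a unitary representation $U$ of a Lie group with Lie algebra $\g$, we
write $U(\exp tx)=e^{t\partial U(x)}$ and
$C_U:=\{x\in\g\colon -i\partial U(x)\geq0\}$.
\end{itemize}

\section{Real subspaces}
\label{sec:2}

In this section we express spectral properties of a modular operator in terms of
the symplectic form $\Im\la\cdot,\cdot\ra$. We refer to \cite{Lo08} for the basic
theory of standard subspaces.

\subsection{Almost isotropic vectors}

Let $\sH\subseteq\cH$ be a closed real subspace and let $\Pi_\sH$ be the
projection onto $\sH$ which is orthogonal for $\Re\la\cdot,\cdot\ra$. The real
linear operator $T_\sH:=\Pi_\sH\, i\,\Pi_\sH$ is a skew-symmetric contraction,
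commutes with $\Pi_\sH$, and satisfies
\[ \Im\la\xi,\eta\ra=\Re\la T_\sH\xi,\eta\ra\quad\mbox{ for }\quad\xi,\eta\in\sH.\]

\begin{defn}
For $0\leq\delta<1$, we define the real orthogonal projection
\[ Q^\delta_\sH:=\Pi_\sH\,\chi_{[0,\delta^2]}(-T_\sH^2).\]
\end{defn}

The range of $Q^0_\sH$ is $\sH\cap\sH'$. In general, the range of $Q^\delta_\sH$
lies in $\sH$, and
\begin{equation}\label{eq:iso}
|\Im\la\xi,\eta\ra|\leq\delta\,\|\xi\|\,\|\eta\|\quad\mbox{ for }\quad
\xi\in Q^\delta_\sH\cH,\ \eta\in\sH.
\end{equation}

\subsection{Modular operators and tensor squares}

We now assume that $\sH$ is {\it separating}, i.e., $\sH\cap i\sH=\{0\}$. Then
$\sH$ is a standard subspace of the closure of $\sH+i\sH$. On this Hilbert space
we have the modular objects $(\Delta,J)$. They satisfy $J\Delta J=\Delta^{-1}$,
$J\sH\subseteq\sH'$, and $\sH=\{\xi\colon\Delta^{1/2}\xi=J\xi\}$. We put
$L:=\log\Delta$. The following lemma is well known.

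\begin{lem}\label{lem:mod}
Let $\xi\in\sH$ and $\mu_\xi(B):=\|\chi_B(L)\xi\|^2$. Then the following
assertions hold:
\begin{itemize}
\item[\rm(a)] $Q^\delta_\sH\xi=\chi_{[-\eps,\eps]}(L)\xi$ for
$\delta=\tanh(\eps/2)$.
\item[\rm(b)] $\mu_\xi(-B)=\int_Be^s\,d\mu_\xi(s)$ for every Borel set
$B\subseteq\R$.
\end{itemize}
\end{lem}

\begin{proof}
(a) If $f$ is a bounded Borel function with $f(-s)=\overline{f(s)}$, then $f(L)$
commutes with $J$ and $\Delta$, hence preserves $\sH$ and $J\sH$. As
$e^{L/2}\xi=J\xi$, we have
\[ i\xi=-i\tanh(L/2)\xi+i\cosh(L/2)^{-1}J\xi.\]
The first summand lies in $\sH$. The second lies in $i\sH'$, which is the real
orthogonal complement of $\sH$. Thus $T_\sH=-i\tanh(L/2)$ and
$-T_\sH^2=\tanh^2(L/2)$ on $\sH$, and (a) follows.

(b) We have $J\chi_{-B}(L)\xi=\chi_B(L)J\xi=\chi_B(L)e^{L/2}\xi$.
\end{proof}

The projections $Q^\delta_\sH$ with small $\delta$ only see the spectrum of $L$
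near $0$. To reach the whole spectrum, we pass to $\sH\otimes\sH$, the closed real
span of the tensors $\xi\otimes\eta$ with $\xi,\eta\in\sH$. A tensor product of
standard subspaces is standard, and its modular group is the tensor product of
the modular groups (\cite[\S 8.2]{NO23}; see also \cite{LMR16}). So
$\sH\otimes\sH$ is separating, with modular group
$\Delta^{it}\otimes\Delta^{it}$.

\begin{lem}\label{lem:ac}
If $\zeta\in\sH$ satisfies
\[ \liminf_{\delta\to0+}\ \delta^{-1}
\|Q^\delta_{\sH\otimes\sH}(\zeta\otimes\zeta)\|^2<\infty,\]
then $\mu_\zeta$ is absolutely continuous.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:mod}(b), the measure $d\sigma(s):=e^{s/2}d\mu_\zeta(s)$ is
finite and invariant under $s\mapsto-s$. For $\eps>0$, let
$k_\eps(u):=\eps^{-1}\sigma([u-\eps,u])$ and $\delta:=\tanh(\eps/2)\leq\eps/2$.
Fubini's Theorem, the symmetry of $\sigma$, and Lemma~\ref{lem:mod}(a) for
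$\sH\otimes\sH$ yield
\begin{align*}
\|k_\eps\|_2^2
&\leq\eps^{-1}(\sigma\times\sigma)\{|s-s'|\leq\eps\}
=\eps^{-1}(\sigma\times\sigma)\{|s+s'|\leq\eps\}\\
&\leq\eps^{-1}e^{\eps/2}(\mu_\zeta\times\mu_\zeta)\{|s+s'|\leq\eps\}
\leq\frac{e^{\eps/2}}{2\delta}\,
\|Q^\delta_{\sH\otimes\sH}(\zeta\otimes\zeta)\|^2.
\end{align*}
Hence $\|k_{\eps_n}\|_2\leq c$ for some $c>0$ and some sequence $\eps_n\to0$.
For $f\in C_c(\R)$ we obtain
$|\int f\,d\sigma|=\lim_n|\int fk_{\eps_n}|\leq c\|f\|_2$. So $\sigma$ has a
density in $L^2(\R)$, and $\mu_\zeta$ is absolutely continuous.
\end{proof}

\section{Wedge domains as semigroups of endomorphisms}
\label{sec:3}

In this section we study a real subspace that is mapped into itself by the
translations from a two-dimensional wedge domain. The boosts need not be
represented on the Hilbert space. They enter only through a holomorphic
function on the tube domain.

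\subsection{The modular time on the tube domain}

On $\R^2$, with the causal cone $C=\{(t,a)\colon t\geq|a|\}$, we consider the
boost generator $h(t,a)=(a,t)$. The vectors $x_\pm:=(\pm1,1)$ satisfy
$hx_\pm=\pm x_\pm$, and $C=C_+-C_-$ for $C_\pm:=[0,\infty)x_\pm$. The wedge
domain is
\[ W:=\{y\in\R^2\colon hy\in C^0\}=(C_++C_-)^0=\{(t,a)\colon a>|t|\},\]
where the superscript $0$ denotes the interior. In the coordinates
$z=z_+x_++z_-x_-$ on $\C^2$, the modular flow is
$\alpha_\theta(z_+,z_-)=(e^\theta z_+,e^{-\theta}z_-)$. The Wick rotation
$\alpha_{-\pi i/2}$ maps the tube domain $\R^2+iC^0$ onto
\[ \cT:=\{(z_+,z_-)\colon\Re z_+>0,\ \Re z_->0\}.\]
The KMS description from \cite{NO23} here says that $W$ consists of those
$y\in\R^2$ for which $\theta\mapsto\alpha_\theta(y)$ maps the strip
$\cS:=\{\theta\in\C\colon|\Im\theta|<\pi/2\}$ into $\cT$. Up to a real constant,
all these orbit maps are inverted by the {\it modular time}
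\[ \vartheta\colon\cT\to\cS,\qquad
\vartheta(z_+,z_-):=\tfrac12(\log z_+-\log z_-).\]
Composing it with a conformal map from $\cS$ to the unit disc, we obtain
\[ \phi(z_+,z_-):=-\tanh\big(\tfrac12\vartheta(z_+,z_-)\big)
=\frac{\sqrt{z_-}-\sqrt{z_+}}{\sqrt{z_-}+\sqrt{z_+}},\]
with principal branches throughout. This function is holomorphic on $\cT$ and
real on $W$. For $(E,p)\in\R^2$ we put
\[ b(E,p):=\Im\phi\big(1-i(p+E),\,1-i(p-E)\big).\]

\begin{lem}\label{lem:b}
The following assertions hold:
\begin{itemize}
\item[\rm(a)] $|\phi|<1$ on $\cT$.
\item[\rm(b)] $b(-E,-p)=-b(E,p)$, $b(0,p)=0$, and $b(E,p)>0$ for $E>0$.
\item[\rm(c)] $b(E,p)\geq\frac1{20}\min(E,1)$ for $E\geq0$ and $|p|\leq1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $u:=\sqrt{z_-}$ and $v:=\sqrt{z_+}$. Then $u\overline v=|uv|e^{i\gamma}$ with
$\gamma=-\Im\vartheta\in(-\frac\pi2,\frac\pi2)$, and
\[ |u+v|^2-|u-v|^2=4|uv|\cos\gamma>0,\qquad
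\Im\phi=\frac{2|uv|\sin\gamma}{|u+v|^2}.\]
The first relation proves (a). For $z_\pm=1-i(p\pm E)$ we have
\[ \gamma=\frac12\int_{p-E}^{p+E}\frac{ds}{1+s^2},\]
so that $b(E,p)$ has the sign of $E$. Replacing $(E,p)$ by $(-E,-p)$ conjugates
$z_\pm$, and hence $\phi$. This proves (b).

Now let $E\geq0$ and $|p|\leq1$. Then $\gamma\geq\frac15\min(E,1)$. From
$|z_\pm|\geq1$ and $|z_+-\overline{z_-}|=2|p|\leq2$ we get
$\frac12\leq|u/v|\leq2$, and thus $2|uv|\geq\frac49(|u|+|v|)^2$. With
$\sin\gamma\geq\frac2\pi\gamma$, we find
$b(E,p)\geq\frac8{45\pi}\min(E,1)$, which implies (c).
\end{proof}

\subsection{An endomorphism with positive imaginary part}

Let $\widehat U(t,a)=e^{i(tH+aP)}$ be a continuous unitary representation of
$\R^2$ on a Hilbert space $\widehat\cH$, and let $\sV\subseteq\widehat\cH$ be a
closed real subspace with
\begin{equation}\label{eq:endo}
\widehat U(y)\sV\subseteq\sV\quad\mbox{ for }\quad y\in\overline W.
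\end{equation}
All functions of $H$ and $P$ are defined by their joint spectral measure. In
particular, $P_\pm:=P\pm H$ is the generator of $s\mapsto\widehat U(sx_\pm)$.

\begin{prop}\label{prop:phi}
The operator $\Phi:=\phi(1-iP_+,1-iP_-)$ is a contraction with
$\Phi\sV\subseteq\sV$, and
\[ \Im\la\xi,\Phi\xi\ra=\la\xi,b(H,P)\xi\ra\quad\mbox{ for }\quad
\xi\in\widehat\cH.\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:b}(a) and the definition of $b$, only the invariance of $\sV$
requires proof. The Cayley transform $c(z):=\frac{z-1}{z+1}$ maps the right half
plane onto the unit disc. By \eqref{eq:endo}, the contractions
\[ w_\pm:=c(1-iP_\pm)=\one-2\int_0^\infty e^{-2s}\,\widehat U(sx_\pm)\,ds\]
preserve $\sV$. The function $\psi:=\phi\circ(c^{-1}\times c^{-1})$ is
holomorphic and bounded on the bidisc. It is real on $(-1,1)^2$, so its Taylor
coefficients are real. For $0<\lambda<1$, the operator
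$\psi(\lambda w_+,\lambda w_-)$ is therefore a norm limit of real polynomials in
$w_+$ and $w_-$, and preserves $\sV$. By dominated convergence, it tends strongly
to $\Phi$ for $\lambda\to1$.
\end{proof}

\begin{prop}\label{prop:rad}
Suppose that one of the following conditions is satisfied:
\begin{itemize}
\item[\rm(i)] $H\geq0$.
\item[\rm(ii)] There exist $\beta>0$ and a conjugation $J$, commuting with
$\widehat U(\R^2)$, such that $e^{-\beta H/2}\xi=J\xi$ for all $\xi\in\sV$.
\end{itemize}
Then $\sV\cap\sV'\subseteq\ker H$.
\end{prop}

\begin{proof}
Let $\xi\in\sV\cap\sV'$ and let $\mu$ be its spectral measure on $\R^2$ for the
pair $(H,P)$. As $\Phi\xi\in\sV$, we have
\[ \int b\,d\mu=\Im\la\xi,\Phi\xi\ra=0.\]
In case (i), $\mu$ is supported by $\{E\geq0\}$, and Lemma~\ref{lem:b}(b) shows
that $\mu(\{E>0\})=0$.

In case (ii), we have $J\chi_{-B}(H,P)=\chi_B(H,P)J$ for Borel sets
$B\subseteq\R^2$, and hence $\mu(-B)=\int_Be^{-\beta E}\,d\mu$. Since $b$ is odd,
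\[ 0=\int b\,d\mu=\int_{\{E>0\}}(1-e^{-\beta E})\,b(E,p)\,d\mu(E,p).\]
Thus $\mu(\{E>0\})=0$, and then also $\mu(\{E<0\})=0$.
\end{proof}

\section{Expanding families of real subspaces}
\label{sec:4}

In this section $U(t)=e^{itH}$ is a continuous unitary one-parameter group
on~$\cH$. We introduce the families of subspaces that model concentric double
cones and attach to each of them a subspace of the kind studied in
Section~\ref{sec:3}.

\subsection{The wedge of an expanding family}

\begin{defn}
Let $I\subseteq\R$ be an open interval. A family $(\sH_r)_{r\in I}$ of closed
real subspaces of $\cH$ is called {\it expanding} if
\[ U(t)\sH_r\subseteq\sH_{r'}\quad\mbox{ for }\quad r,r'\in I,\ |t|\leq r'-r.\]
We call it {\it thermal} if all $\sH_r$ are contained in a standard subspace
$\sK\subseteq\cH$ with $\Delta_\sK=e^{-\beta H}$ for some $\beta>0$.
\end{defn}

We extend an expanding family to all of $\R$ as follows. For $r\leq\inf I$ we put
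$\sH_r:=\{0\}$. For $r\geq\sup I$ we put $\sH_r:=\sK$ in the thermal case and
$\sH_r:=\cH$ otherwise. The extended family is again expanding. We abbreviate
$Q_r^\delta:=Q^\delta_{\sH_r}$.

\begin{lem}\label{lem:meas}
For an expanding family, the following assertions hold:
\begin{itemize}
\item[\rm(a)] The map $r\mapsto Q_r^\delta\zeta$ is Borel for all
$\zeta\in\cH$ and $\delta\in[0,1)$.
\item[\rm(b)] For all but countably many $r$, the subspace
$\bigcup_{r'<r}\sH_{r'}$ is dense in $\sH_r$.
\end{itemize}
\end{lem}

\begin{proof}
The projections $\Pi_r:=\Pi_{\sH_r}$ increase with $r$, so the functions
$r\mapsto\|\Pi_r\zeta\|^2$ are monotone. By polarization and separability,
$r\mapsto\Pi_r\zeta$ is Borel for every $\zeta$. This property of bounded operator
families is preserved by sums, products and strong limits of sequences. Since
$\chi_{[0,\delta^2]}$ is a bounded pointwise limit of polynomials on $[0,1]$,
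(a) follows. The conclusion of (b) holds at every common continuity point of the
functions $\|\Pi_r\zeta\|^2$, where $\zeta$ runs through a countable dense subset
of $\cH$.
\end{proof}

On $\widehat\cH:=L^2(\R,\cH)$ we now consider
\begin{equation}\label{eq:V}
(\widehat U(t,a)\xi)(r):=U(t)\xi(r-a),\qquad
\sV:=\{\xi\in\widehat\cH\colon\xi(r)\in\sH_r\mbox{ for almost every }r\}.
\end{equation}
The generators of $\widehat U$ are $H$, acting pointwise, and $P=i\frac d{dr}$.
The real subspace $\sV$ is closed. It satisfies \eqref{eq:endo} because
$U(t)\sH_{r-a}\subseteq\sH_r$ for $a\geq|t|$.

\begin{thm}\label{thm:rad}
Let $(\sH_r)_{r\in I}$ be an expanding family. If $H\geq0$, or if the family is
thermal, then
\[ \sH_r\cap\sH_r'\subseteq\ker H\quad\mbox{ for almost every }\quad r\in I.\]
\end{thm}

\begin{proof}
Proposition~\ref{prop:rad} applies to \eqref{eq:V}; in the thermal case we let $J$
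act pointwise by $J_\sK$. For $\zeta\in\cH$, the function
$\xi(r):=e^{-r^2}Q_r^0\zeta$ is measurable by Lemma~\ref{lem:meas}(a), and it
belongs to $\sV\cap\sV'$. Hence $H\xi=0$, which means that
$Q_r^0\zeta\in\ker H$ for almost every $r$. We conclude by letting $\zeta$ run
through a countable dense subset of $\cH$.
\end{proof}

\subsection{Absolute continuity}

For the rest of this section we assume that $H\geq0$. If $\nu_\zeta$ denotes the
spectral measure of $\zeta\in\cH$ for $H$, we put
\[ \|\zeta\|_-^2:=\int_{[0,\infty)}\frac{d\nu_\zeta(E)}{\min(E,1)}\in[0,\infty].\]
The following estimate is a quantitative form of Theorem~\ref{thm:rad}.

\begin{prop}\label{prop:av}
For every expanding family, $r_1\in\R$, $0<\delta<1$ and $\zeta\in\cH$, we have
\[ \int_{r_1-1}^{r_1+1}\|Q_r^\delta\zeta\|^2\,dr\leq100\,\delta\,\|\zeta\|_-^2.\]
\end{prop}

\begin{proof}
We may assume that $\|\zeta\|_-<\infty$. With
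$f(r):=\frac{\sin(r-r_1)}{r-r_1}$, we define
\[ Z(r):=f(r)\zeta\quad\mbox{ and }\quad\xi(r):=f(r)Q_r^\delta\zeta.\]
Then $\xi\in\sV$ and $\|\xi\|^2=\Re\la Z,\xi\ra$. The operator $B:=b(H,P)$ is
positive. Since $\Phi\xi\in\sV$, Proposition~\ref{prop:phi} and \eqref{eq:iso}
give
\begin{equation}\label{eq:B}
\la\xi,B\xi\ra=\int_\R\Im\la\xi(r),(\Phi\xi)(r)\ra\,dr
\leq\delta\,\|\xi\|\,\|\Phi\xi\|\leq\delta\,\|\xi\|^2.
\end{equation}

The Fourier transform of $f$ is supported in $[-1,1]$, and $\|f\|_2^2=\pi$. So
the spectral measure of $Z$ for $(H,P)$ is the product of $\nu_\zeta$ with a
measure of mass $\pi$ on $[-1,1]$. By Lemma~\ref{lem:b}(c), we can write
$Z=B^{1/2}Y$ with $\|Y\|^2\leq20\pi\|\zeta\|_-^2$. Now \eqref{eq:B} yields
\[ \|\xi\|^2=\Re\la Y,B^{1/2}\xi\ra\leq\|Y\|\,\delta^{1/2}\|\xi\|,\]
so that $\|\xi\|^2\leq20\pi\delta\|\zeta\|_-^2$. The assertion follows because
$f^2\geq\frac23$ on $[r_1-1,r_1+1]$.
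\end{proof}

If $\sH_r$ is separating, then the closure $\cH_r$ of $\sH_r+i\sH_r$ is the
orthogonal sum of the absolutely continuous subspace $\cH_r^{\rm ac}$ and the
singular subspace $\cH_r^{\rm sing}$ of the modular operator $\Delta_{\sH_r}$,
or equivalently of its logarithm. The singular subspace contains all
eigenvectors.

\begin{thm}\label{thm:ac}
If $H\geq0$ and $(\sH_r)_{r\in I}$ is an expanding family of separating
subspaces, then
\[ \cH_r^{\rm sing}\subseteq\ker H\quad\mbox{ for almost every }\quad r\in I.\]
\end{thm}

\begin{proof}
Let $r_0\in I$, $\zeta_0\in\sH_{r_0}$, $t\in\R$, and put
$\zeta:=U(t)\zeta_0-\zeta_0$. Then $\zeta\in\sH_r$ for $r\geq r_0+|t|$. Moreover,
$\|\zeta\|_-<\infty$, because $|e^{itE}-1|^2$ is bounded by a multiple of
$\min(E,1)$.

The family $(\sH_r\otimes\sH_r)_{r\in I}$ is expanding for $U\otimes U$. The
generator of this group is positive, and with respect to it we have
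$\|\zeta\otimes\zeta\|_-\leq\|\zeta\|_-\|\zeta\|$. By Proposition~\ref{prop:av}
and Fatou's Lemma,
\[ \liminf_{n\to\infty}\ n\,
\|Q^{1/n}_{\sH_r\otimes\sH_r}(\zeta\otimes\zeta)\|^2<\infty
\quad\mbox{ for almost every }\quad r\in I.\]
Lemma~\ref{lem:ac} now shows that
\begin{equation}\label{eq:inac}
U(t)\zeta_0-\zeta_0\in\cH_r^{\rm ac}
\end{equation}
for almost every $r\in I$ with $r>r_0+|t|$.

We let $r_0$ and $t$ run through the rational numbers and $\zeta_0$ through a
countable dense subset of $\sH_{r_0}$. As $\cH_r^{\rm ac}$ is closed, we obtain a
null set $N$ such that \eqref{eq:inac} holds for all $r\in I\setminus N$,
$r_0\in I\cap\Q$, $\zeta_0\in\sH_{r_0}$ and $|t|<r-r_0$. We add to $N$ the
countable set excluded in Lemma~\ref{lem:meas}(b).

Let $r\in I\setminus N$ and $\eta\in\cH_r^{\rm sing}$, and write
$\eta=\eta_0+\eta_1$ with $\eta_0\in\ker H$ and $\eta_1\bot\ker H$. For rational
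$r_0<r$ and $\zeta_0\in\sH_{r_0}$, the function
$F(z):=\la\eta,e^{izH}\zeta_0\ra$ is continuous for $\Im z\geq0$ and holomorphic
for $\Im z>0$. By \eqref{eq:inac} it is constant on a real interval, hence
constant. Therefore
\[ \la\eta_1,\zeta_0\ra=F(0)-\lim_{y\to\infty}F(iy)=0.\]
These vectors $\zeta_0$ are dense in $\sH_r$, so $\eta_1$ is orthogonal to
$\cH_r$. In particular $\|\eta_1\|^2=\la\eta_1,\eta\ra=0$.
\end{proof}

\section{Nets of von Neumann algebras}
\label{sec:5}

In this section we first translate Theorems~\ref{thm:rad} and \ref{thm:ac} into
the language of operator algebras. We then apply the result to nets on Minkowski
space and on homogeneous spaces.

\subsection{Expanding families of algebras}

\begin{thm}\label{thm:alg}
Let $U(t)=e^{itH}$, let $\Omega\in\ker H$ be a unit vector, and put
$\omega:=\la\Omega,\cdot\,\Omega\ra$. Let $I$ be an open interval and let
$(\cM_r)_{r\in I}$ be von Neumann algebras on $\cH$ for which $\Omega$ is
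separating and
\[ U(t)\cM_rU(-t)\subseteq\cM_{r'}\quad\mbox{ for }\quad|t|\leq r'-r.\]
Suppose that one of the following conditions is satisfied:
\begin{itemize}
\item[\rm(i)] $H\geq0$.
\item[\rm(ii)] All $\cM_r$ are contained in a von Neumann algebra for which
$\Omega$ is cyclic and separating, with modular operator $e^{-\beta H}$ for some
$\beta>0$.
\end{itemize}
Then the following assertions hold for almost every $r\in I$:
\begin{itemize}
\item[\rm(a)] The centralizer $\cM_r^\omega$ commutes with $U(\R)$.
\item[\rm(b)] If $\ker H=\C\Omega$, then $\cM_r^\omega=\C\one$, and $\cM_r$ is
either $\C\one$ or a factor of type~{\rm III}$_1$.
\item[\rm(c)] If $\ker H=\C\Omega$ and $H\geq0$, then the modular operator of
$(\cM_r,\Omega)$ has purely absolutely continuous spectrum on
$\overline{\cM_r\Omega}\cap\Omega^\bot$.
\end{itemize}
\end{thm}

\begin{proof}
The closures $\sH_r$ of $\{A\Omega\colon A=A^*\in\cM_r\}$ form an expanding family
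of separating subspaces, which is thermal in case (ii). The modular operator of
$\sH_r$ is that of $(\cM_r,\Omega)$ on $\overline{\cM_r\Omega}$.

(a) Let $A=A^*\in\cM_r^\omega$. For $B=B^*\in\cM_r$ we have
$2i\Im\la A\Omega,B\Omega\ra=\omega([A,B])=0$, so that
$A\Omega\in\sH_r\cap\sH_r'$. If $r$ is outside the null set from
Theorem~\ref{thm:rad}, it follows that $A\Omega\in\ker H$. For small $t$, the
operator $U(t)AU(-t)-A$ lies in some $\cM_{r'}$ and annihilates $\Omega$, hence
vanishes. By the group law, it vanishes for all $t$.

(b) In this case the preceding argument gives $A\Omega\in\C\Omega$, and thus
$A\in\C\one$. The second assertion follows from Lemma~\ref{lem:erg}.

(c) follows from Theorem~\ref{thm:ac}.
\end{proof}

\subsection{Minkowski space}

\begin{thm}\label{thm:mink}
{\rm(The type of double cone algebras)}
Let $\cA$ be a net on Minkowski space, acting on a separable Hilbert space of
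dimension $>1$ and satisfying {\rm(Iso), (Cov), (Vac)} and {\rm(RS)}. Let $\cO$
be a bounded open convex neighborhood of $0$, for instance $\cO=\cD_1$. Then the
following assertions hold for almost every $R>0$:
\begin{itemize}
\item[\rm(a)] $\cA(R\cO)$ is a factor of type~{\rm III}$_1$.
\item[\rm(b)] The centralizer of the vacuum state in $\cA(R\cO)$ is $\C\one$.
\item[\rm(c)] The modular operator of $(\cA(R\cO),\Omega)$ has purely absolutely
continuous spectrum on~$\Omega^\bot$.
\end{itemize}
\end{thm}

\begin{proof}
Choose $c>0$ with $\pm ce_0\in\cO$. For $|t|\leq R'-R$, convexity gives
\[ R\cO+tce_0\subseteq R\cO+|t|\cO\subseteq R'\cO.\]
So Theorem~\ref{thm:alg} applies to $\cM_R:=\cA(R\cO)$ and the generator $cH$.
Since $\Omega$ is cyclic for $\cM_R$, this algebra is not $\C\one$.
\end{proof}

For a Poincar\'e covariant net, (a)--(c) thus hold for all double cones whose
radius lies outside one fixed null set.

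\begin{cor}\label{cor:split}
Assume, in addition, the split property: for $R<R'$ there exists a type~{\rm I}
factor between $\cA(\cD_R)$ and $\cA(\cD_{R'})$. Then, for almost every $R$, the
algebra $\cA(\cD_R)$ is the unique injective factor of type~{\rm III}$_1$ with
separable predual.
\end{cor}

\begin{proof}
Let $\cM:=\cA(\cD_R)$ and let $\cN\subseteq\cM$ be generated by the
$\cA(\cD_{R'})$ with $R'<R$. Then $\cN$ is generated by an increasing sequence of
type I factors, hence injective. By Lemma~\ref{lem:meas}(b), for all but countably
many $R$, the algebras $\cN$ and $\cM$ define the same standard subspace, and
thus have the same modular conjugation $J$. Then
$\cN'=J\cN J\subseteq J\cM J=\cM'$, so that $\cN=\cM$. We conclude with
Theorem~\ref{thm:mink} and Haagerup's uniqueness theorem (\cite{Ha87}).
\end{proof}

The null set disappears if the members of the family are related by symmetries.

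\begin{cor}
Let $\cA$ be as in Theorem~\ref{thm:mink}. Then {\rm(a)--(c)} hold for
$\cA(\cO)$ in each of the following cases:
\begin{itemize}
\item[\rm(i)] $\cO\neq\emptyset$ is bounded, open and convex, and the dilations
are implemented on $\cA$ by unitaries fixing $\Omega$.
\item[\rm(ii)] $\cO\neq\emptyset$ is an open convex cone and $\Omega$ is
separating for $\cA(\cO)$. This includes the convex spacelike cones of a local
net.
\end{itemize}
\end{cor}

\begin{proof}
(i) We may assume that $0\in\cO$. All pairs $(\cA(R\cO),\Omega)$ are unitarily
equivalent, so the assertion follows from Theorem~\ref{thm:mink}.

(ii) We may assume that the apex is $0$. Choose $v$ with $v\pm e_0\in\cO$ and put
$\cO_r:=\cO-rv$. Then $\cO_r+te_0\subseteq\cO_{r'}$ for $|t|\leq r'-r$, and all
pairs $(\cA(\cO_r),\Omega)$ are unitarily equivalent. Now we apply
Theorem~\ref{thm:alg}.
\end{proof}

\subsection{Homogeneous spaces}

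Let $M$ be a homogeneous space of the connected Lie group $G$ with Lie
algebra~$\g$. We consider an isotone net $\cA$ of von Neumann algebras on $M$
which is covariant under a continuous unitary representation $U$ of $G$, and a
$U(G)$-fixed unit vector $\Omega$.

\begin{thm}\label{thm:hom}
Let $W_M\subseteq M$ be an open subset for which $\Omega$ is cyclic and
separating for $\cA(W_M)$, and let $x\in\g$ satisfy
$\ker\partial U(x)=\C\Omega$. Suppose that one of the following conditions is
satisfied:
\begin{itemize}
\item[\rm(i)] $x\in C_U$.
\item[\rm(ii)] {\rm(Bisognano--Wichmann property)} The modular operator $\Delta$
of $(\cA(W_M),\Omega)$ satisfies $\Delta^{-it/2\pi}=U(\exp tx)$ for $t\in\R$.
\end{itemize}
Let $(\cO_r)_{r\in I}$ be open subsets of $W_M$ such that, for some $c>0$,
\begin{equation}\label{eq:geo}
\exp(tx).\cO_r\subseteq\cO_{r'}\quad\mbox{ for }\quad c|t|\leq r'-r.
\end{equation}
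Then, for almost every $r\in I$, the state defined by $\Omega$ has trivial
centralizer in $\cA(\cO_r)$, and this algebra is $\C\one$ or a factor of
type~{\rm III}$_1$.
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:alg}(b) to $\cM_r:=\cA(\cO_r)$ and
$H:=-ic^{-1}\partial U(x)$. In case (ii), we have $\beta=2\pi c$.
\end{proof}

\begin{ex}
(a) For any $\rho\in C_c^\infty(W_M,\R)$, the sets $\cO_r:=\{\rho<r\}$, $r<0$,
satisfy \eqref{eq:geo}, because the derivative of $\rho$ along the flow of $x$ is
bounded.

(b) Let $M$ be a causal homogeneous space, let $x=h$ be an Euler element, and let
$W_M$ be a connected component of the positivity domain of the modular vector
field, as in \cite{NO23,MN24}. For $m\in W_M$ and $r>0$, let $\cO_r$ be the
intersection of the chronological future of $\exp(-rh).m$ with the chronological
past of $\exp(rh).m$, both formed in $W_M$. These double cones satisfy
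\eqref{eq:geo} with $c=1$, because the modular orbit of $m$ is timelike. If $\g$
is simple, then $\ker\partial U(h)$ is the space of $G$-fixed vectors by
Mautner's Lemma, so the hypothesis on the kernel means that the vacuum is
unique. This covers de Sitter space and anti de Sitter space of dimension at
least four. For de Sitter space only (ii) is available.
\end{ex}

\section{Nets with exceptional radii}
\label{sec:6}

In this section we show that the null set in Theorem~\ref{thm:mink} cannot be
omitted. The construction does not use the preceding sections. It exploits the
familiar fact that a free field in one more dimension defines many local nets
on Minkowski space.

\begin{thm}\label{thm:ex}
Let $d\geq2$ and let $R_1,R_2,\ldots$ be distinct positive numbers. Then there
exists a local, weakly additive, Poincar\'e covariant net $\cA$ on $\R^{1,d-1}$,
satisfying {\rm(Iso), (Cov), (Vac)} and {\rm(RS)}, for which none of the algebras
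$\cA(\cD_{R_n})$ is a factor.
\end{thm}

\begin{proof}
Let $\cF$ be the net of the free massive scalar field on
$\R^{1,d}=\R^{1,d-1}\times\R$, in its vacuum representation. We write $w(f)$ for
the Weyl operator of a real test function $f$. The proper orthochronous
Poincar\'e group $G$ of $\R^{1,d-1}$ acts on the first factor. For a double cone
$\cD\subseteq\R^{1,d-1}$ of radius $R$, let $\widehat\cD\subseteq\R^{1,d}$ be the
double cone with the same tips. Then $\widehat\cD\subseteq\cD\times(-R,R)$, and
$\cD\mapsto\widehat\cD$ is isotone and $G$-equivariant.

We choose inductively bounded open intervals $I_n\subseteq(3R_n,\infty)$ with
\[ {\rm dist}(I_n,I_k)>2\max(R_n,R_k)\quad\mbox{ for }\quad k\neq n.\]
We also choose real functions $f_n\in C_c^\infty(\cD_{R_n}\times I_n)$ which are
invariant under ${\rm SO}_{d-1}(\R)$ and for which $w(f_n)\notin\C\one$. A
non-zero product of a function of $x_0$ and an invariant function of the other
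variables will do, because its Fourier transform does not vanish identically on
the mass shell.

For $\cD=g\cD_R$ with $g\in G$, let $\cA(\cD)$ be the von Neumann algebra
generated by
\begin{itemize}
\item the algebra $\cF(\widehat\cD)$,
\item the algebras $\cF(\cD\times I_k)$ for all $k$ with $R_k<R$,
\item the operator $w(f_n\circ g^{-1})$, if $R=R_n$ for some $n$.
\end{itemize}
The stabilizer of $\cD_R$ in $G$ is ${\rm SO}_{d-1}(\R)$, so this assignment is
well-defined and covariant. It is isotone because a proper inclusion of double
cones strictly increases the radius. For an open set $\cO$, let $\cA(\cO)$ be
generated by the $\cA(\cD)$ with $\cD\subseteq\cO$. Property (Vac) is inherited
from $\cF$. From
\[ \cF(\widehat\cD)\subseteq\cA(\cD)\subseteq\cF(\cD\times\R)\]
we obtain locality and (RS).

To verify weak additivity, suppose that $A=A^*$ commutes with all translates of
$\cA(\cD)$. For $B=B^*\in\cA(\cD)$, the function
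$t\mapsto\la A\Omega,e^{itH}B\Omega\ra$ is real, hence constant because $H\geq0$.
By (RS), this implies $A\Omega\in\ker H$, and then $A\in\C\one$.

Finally, let $\cD=\cD_{R_n}$. The time coordinates of any two points of
$\cD\times\R$ differ by less than $2R_n$. Hence $\cD\times I_n$ is spacelike to
$\widehat\cD$ and to all $\cD\times I_k$ with $k\neq n$. So $w(f_n)$ is a
non-scalar central element of $\cA(\cD)$.
\end{proof}

\section{Open problems}
\label{sec:7}

\begin{prob}\label{prob:1}
The nets from Theorem~\ref{thm:ex} jump at the exceptional radii. Does
Theorem~\ref{thm:mink}(a) hold for every double cone if the net is Poincar\'e
covariant and additive, or if it satisfies Haag duality? Our argument integrates
over the radius and gives no information on a single one.
\end{prob}

\begin{prob}
Theorem~\ref{thm:ac} does not hold for all thermal families, as the constant
family $\sH_r=\sK$ shows when $H$ has a non-zero eigenvalue. Does it hold for
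thermal families if $H$ has purely absolutely continuous spectrum on
$(\ker H)^\bot$? This would extend Theorem~\ref{thm:mink}(c) to de Sitter space.
\end{prob}

\appendix

\section{States with trivial centralizer}

The following lemma is known (cf.\ \cite{Lo79}). We include its short proof.

\begin{lem}\label{lem:erg}
Let $\omega$ be a faithful normal state of a von Neumann algebra
$\cM\neq\C\one$. If $\cM^\omega=\C\one$, then $\cM$ is a factor of
type~{\rm III}$_1$.
\end{lem}

\begin{proof}
The center is contained in $\cM^\omega$, so $\cM$ is a factor. The centralizer is
the fixed point algebra of the modular group $\sigma$ of $\omega$. The Connes
spectrum $\Gamma(\sigma)$ is the intersection of the spectra of the restrictions
of $\sigma$ to $e\cM e$, where $e$ runs through the non-zero projections of
$\cM^\omega$. It is a closed subgroup of $\R$, and $\cM$ is of type III$_1$ if
and only if $\Gamma(\sigma)=\R$ (\cite{Co73}). Here only $e=\one$ occurs, so that
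$\Gamma(\sigma)$ is the spectrum of $\sigma$.

Suppose that $\Gamma(\sigma)\neq\R$. Then $\sigma$ is periodic, so $\cM$ is the
weakly closed span of elements $A$ with $\|A\|=1$ and
$\sigma_t(A)=\lambda^{it}A$ for some $\lambda>0$. The operators $A^*A$ and $AA^*$
are fixed by $\sigma$, hence equal to $\one$. The KMS relation
$\omega(AA^*)=\lambda\,\omega(A^*A)$ then gives $\lambda=1$. Thus
$\cM=\cM^\omega=\C\one$, a contradiction.
\end{proof}

\end{document}
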